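# Strong property (T) and vanishing of cohomology below the rank for Banach spaces of nontrivial type

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bader, Furman, Gelander and Monod proved that higher rank groups and their lattices have the fixed point property for $L^p$-spaces. We extend this to all Banach spaces of nontrivial type by proving Lafforgue's strong Banach property (T) for all these groups. For simple groups in characteristic zero and their lattices, we also prove that cohomology with coefficients in such a space vanishes in every degree below the rank when there are no invariant vectors. The superreflexive case was conjectured by Bader and Sauer.

## 1. Introduction

A *higher rank group* is a finite product of connected simple Lie groups of real rank at least 2 and of almost simple algebraic groups of split rank at least 2 over non-Archimedean local fields. Infinite centre is allowed.

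For $1<p_0\le2$ and $T<\infty$, let $\mathcal E=\mathcal E(p_0,T)$ be the class of Banach spaces in which
$$\Big(\mathbb E\big\|\sum\varepsilon_ix_i\big\|^2\Big)^{1/2}\le T\Big(\sum\|x_i\|^{p_0}\Big)^{1/p_0}$$
for all finite families $(x_i)$, where the $\varepsilon_i$ are independent random signs. By Minkowski's inequality, $\mathcal E$ is stable under $X\mapsto L^2(\Omega;X)$. A space has *nontrivial type* if it lies in some such class. All superreflexive spaces do, as do some nonreflexive spaces.

### Previous results

Theorem B of [BFGM] says that affine isometric actions of higher rank algebraic groups and their lattices on $L^p$, $1<p<\infty$, have fixed points. It also covers subspaces and quotients of $L^p$ for most $p$. It has since been improved in two directions.

*More spaces.* Over non-Archimedean fields, strong property (T), and hence the fixed point property, holds for all spaces of nontrivial type. This is due to Lafforgue [L1, L2] and Liao [Li], and to de la Salle [dlS] for non-uniform lattices. Lafforgue [L2] asked for the same over $\mathbb R$, and [dlS] calls this the main open problem of the subject.

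For real groups, strong (T) was proved for a restricted class of spaces in [dLdlS1]. The fixed point property for superreflexive spaces was proved by Oppenheim [O] and de Laat–de la Salle [dLdlS2]. Recently Yao [Y] answered Lafforgue's question for $\mathrm{SL}_3(\mathbb R)$ and its lattices. By [dlS, Theorem 1.5], Yao's estimate covers the simple Lie groups whose Lie algebra contains $\mathfrak{sl}_3(\mathbb R)$. It leaves out, for instance, $\mathrm{Sp}_4(\mathbb R)$, $\mathrm{Sp}_4(\mathbb Z)$, $\mathrm{SO}(2,n)$ and $\mathrm{SU}(2,n)$.

*Higher degrees.* Vanishing of cohomology below the rank for lattices was proved for unitary coefficients by Bader–Sauer [BS1], and for $L^p$-coefficients, $1\le p<\infty$, by Bader–Bader–Bader–Sauer [BBBS]. A version for noncommutative $L^p$-spaces is announced in [BS2]. The statement for all superreflexive spaces is Conjecture 7 of [BS2].

### New results

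Throughout, $\ell$ is the word length for a compact symmetric generating neighbourhood of the identity.

**Theorem A.** *Every higher rank group, and every lattice in one, has strong property (T) with respect to every class $\mathcal E(p_0,T)$. More precisely, it has de la Salle's property $(*_{\mathcal E})$, recalled in §2. In particular, every continuous uniformly Lipschitz affine action of such a group on a Banach space of nontrivial type has a fixed point.*

**Theorem B.** *Let $G$ be a connected simple Lie group with finite centre, or the group of points of a simply connected almost simple group over a finite extension of $\mathbb Q_p$. Suppose that $G$ has rank $r\ge2$.*

1. *For each $\mathcal E$ there is $s>0$ with the following property. If $\pi$ is a continuous representation of $G$ on $X\in\mathcal E$ with $\sup_g e^{-s\ell(g)}\|\pi(g)\|<\infty$, then $H^j_c(G,X^G)\to H^j_c(G,X)$ is an isomorphism for all $j<r$.*
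2. *Let a lattice $\Gamma<G$ act by linear isometries on a space $X$ of nontrivial type. Then $H^j(\Gamma,X^\Gamma)\to H^j(\Gamma,X)$ is an isomorphism for all $j<r$. If $X^\Gamma=0$, then*
$$H^j(\Gamma,X)=0\quad\text{for all }j<r,$$
*and $H^r(\Gamma,X)$ is Hausdorff.*

Theorem A answers Lafforgue's question in full. Theorem B proves the Bader–Sauer conjecture for these groups, for a larger class of spaces than conjectured.

For an algebraic group that is not simply connected, the isomorphism in (2) holds with $X^{\Gamma^+}$ in place of $X^\Gamma$. Here $\Gamma^+$ is the finite-index subgroup of $\Gamma$ coming from the simply connected cover. Some such proviso is needed, since a disconnected real group can reverse the sign of a Kähler class.

The range $j<r$ is sharp, by [BR] for real groups and by the Steinberg representation for $p$-adic groups. The type assumption cannot be dropped, since $H^1_c(G,L^1_0(G))\ne0$ [BFGM]. We do not treat higher degrees in positive characteristic.

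### Method

In §3 we prove vector-valued sublevel estimates for linear and quadratic polynomials. The quadratic estimate is what handles $\mathrm{Sp}_4$. Iterating Bourgain's inequality over scales is an idea of Lafforgue [L2], and a preliminary localisation to a short frequency interval is also used in [Y].

In §4 we deduce exponential decay of smooth matrix coefficients. We average over nilpotent subgroups, as in [O, dLdlS2], and move through Weyl chambers, as in [L1].

In §6 we show that decay alone forces vanishing below the rank. The use of the opposition complex comes from [BBBS]. We replace their induction over Levi subgroups by an algebraic localisation, so that no spectral gap for subgroups is needed. The passage to lattices in §7 follows [BS1].

## 2. Conventions

Banach spaces are complex; real spaces are handled by complexification. Representations are strongly continuous. We fix $\mathcal E$. We identify group elements with Dirac masses and write convolution as juxtaposition. Put $\mathcal D=C_c^\infty(G)$, where smooth means locally constant in the $p$-adic case.

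### Two-step representations

Following [dlS], a *two-step representation* consists of Banach spaces $X_0,X_1,X_2$ and strongly continuous maps $\pi_i:G\to B(X_i,X_{i+1})$, $i=0,1$, such that $\pi(gh):=\pi_1(g)\pi_0(h)$ depends only on $gh$.

Property $(*_{\mathcal E})$ asks for $s,t,C>0$ and probability measures $m_n$ supported in $\{\ell\le n\}$ with the following property. Whenever $X_1\in\mathcal E$ and $\|\pi_i(g)\|\le Le^{s\ell(g)}$, there is an operator $P_\pi$ such that
$$\|\pi(m_n)-P_\pi\|\le CL^2e^{-tn},\qquad \|\pi(gm_nh)-\pi(m_n)\|\to0\quad(g,h\in G).$$
For an ordinary representation, $P_\pi$ is an equivariant projection onto the invariant vectors. This gives strong property (T).

For a compactly supported measure $\mu$, let $\|\mu\|_s$ be the supremum of $\|\pi(\mu)\|$ over all such two-step representations with $L=1$. Put $|\mu|_s=\int e^{s\ell}d|\mu|$. Translating $\pi_1$ on the left and $\pi_0$ on the right gives another two-step representation. Therefore
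$$\|\mu\|_s\le|\mu|_s,\qquad\|\mu\nu\mu'\|_s\le|\mu|_s\,\|\nu\|_s\,|\mu'|_s.\tag{2.1}$$
Let $\mathcal B_s$ be the Hausdorff completion of the compactly supported measures for $\|\cdot\|_s$.

### The groups

In §§3, 4, 6 and 7, $G$ has rank $r\ge2$ and is one of the following:

* a connected simple Lie group, in which case $k=\mathbb R$ and $\varpi=2$;
* the $k$-points of a simply connected almost $k$-simple group over $k=\mathbb Q_p$, in which case $\varpi=1/p$.

Restriction of scalars reduces finite extensions of $\mathbb Q_p$ to the second case.

Let $\Phi\subset\mathfrak a^*$ be the restricted root system, where $\mathfrak a\cong\mathbb R^r$, and let $\mathfrak g_\alpha$ be the root spaces. The sets $\exp\mathfrak g_\alpha$ generate $G$ (see [M, I.2.3.1] in the $p$-adic case). For each root $\beta$ with $2\beta\notin\Phi$, there is an $\mathfrak{sl}_2$-triple with semisimple element $\beta^\vee$ and nilpotent elements in $\mathfrak g_{\pm\beta}$ [BT, 7.2].

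Let $\Psi$ be the set of roots of maximal length. It is a root system of rank $r$, and there are two cases.

* **Case I.** $\Psi$ is irreducible and simply laced.
* **Case II.** $\Phi$ has type $C_r$ (including $B_2$) or $BC_r$, and $\Psi=\{\pm2e_1,\dots,\pm2e_r\}$.

Let $\Lambda=\mathbb Z\Psi^\vee\subset\mathfrak a$. Evaluating cocharacters at $\varpi^{-1}$ gives a homomorphism $\Lambda\to G$, $H\mapsto a_H$. In the real case this means $a_H=\exp(-(\log 2)H)$. We have
$$\mathrm{Ad}(a_H)=\varpi^{-\alpha(H)}\text{ on }\mathfrak g_\alpha,\qquad \ell(a_H)\le C|H|.$$
For $\delta\in\Psi$, the element $a_{\delta^\vee}$ lies in the group generated by $\exp\mathfrak g_\delta$ and $\exp\mathfrak g_{-\delta}$.

Both main theorems rest on the following result.

**Theorem C.** *There are $s,\kappa>0$ and $P\in\mathcal B_s$, with $gPh=P$ for all $g,h\in G$, such that*
$$\Big\|f_1a_Hf_2-\Big(\int f_1\Big)\Big(\int f_2\Big)P\Big\|_s\le C(f_1,f_2)\,e^{-\kappa|H|}\qquad(f_1,f_2\in\mathcal D,\ H\in\Lambda).$$

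## 3. Vector-valued sublevel estimates

In this section constants depend only on $k$ and $\mathcal E$. We write $\mathbb E_{|t|\le R}$ for the Haar average over a ball in $k$. For $F\ge0$ and $0<R'\le R$, translation invariance gives
$$\mathbb E_{|t|\le R}F(t)\le C\,\mathbb E_{|t|\le2R}\,\mathbb E_{|\tau|\le R'}F(t+\tau).\tag{3.1}$$

Let $\mathbf e$ be the standard additive character of $k$. Write each $\varphi\in C_c^\infty(k)$ as $\varphi(\xi)=\int\check\varphi(y)\mathbf e(y\xi)\,dy$. Fix $\chi\in C_c^\infty(k)$ equal to $1$ on $|\xi|\le1$ and supported in $|\xi|\le2$. For $k=\mathbb Q_p$, take $\chi=1_{\mathbb Z_p}$. The function
$$\psi(\xi)=\chi(\xi/\varpi)-\chi(\xi)$$
is supported in $1\le|\xi|\le2|\varpi|$. Fix also $c\in k$ with $0<|c|\le1/4$.

Let $\rho$ be an isometric representation of a finite-dimensional $k$-vector space $W$ on $X\in\mathcal E$. View $W$ as the space of linear functions on $W^*$. For an affine function $u=w+b$, with $w\in W$ and $b\in k$, define the operator
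$$\varphi(u)=\int\check\varphi(y)\,\mathbf e(yb)\,\rho(yw)\,dy.$$
Its norm is at most $\|\check\varphi\|_1$, uniformly in $u$. It is the image under $\rho$ of a finite measure on $W$ whose Fourier transform is $\varphi\circ u$. Hence these operators commute, and *every polynomial identity among the functions $\varphi\circ u$ also holds for the operators*.

For $w\in W$, we have $\chi(w/\lambda)\to1$ strongly as $|\lambda|\to\infty$. Thus
$$x=\chi(w/\lambda)x+\sum_{n\ge0}\psi\big(w/(\varpi^n\lambda)\big)x\qquad(x\in X,\ \lambda\in k^\times).\tag{3.2}$$

The type assumption enters only through Bourgain's Hausdorff–Young inequality [B1, B2]. It gives $2\le q<\infty$ and $C$, depending only on $\mathcal E$, such that $\|\widehat F\|_{L^q}\le C\|F\|_{L^{q'}}$ for $X$-valued functions on $\mathbb R$ or on a compact abelian group.

The function $\tau\mapsto\chi(u+\tau)x$ is the Fourier transform of $y\mapsto\check\chi(y)\mathbf e(yb)\rho(yw)x$. In the $p$-adic case the latter is supported on $\mathbb Z_p$. So Bourgain's and Hölder's inequalities give
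$$\mathbb E_{|\tau|\le R}\|\chi(u+\tau)x\|\le CR^{-1/q}\|x\|.\tag{3.3}$$

**Lemma 3.1.** *There is $\eta\in(0,1]$ such that, for all affine $u$, all $v\in W$ and all $R>0$,*
$$\mathbb E_{|t|\le R}\|\chi(u+tv)\psi(v)x\|\le CR^{-\eta}\|x\|.$$

*Proof.* Let $K\in k$, with $|K|\ge1$, be a constant to be chosen. By a partition of unity, $\psi$ is a finite sum of smooth functions supported in sets $\{|\xi/\xi_i-1|\le1/|K|\}$, with $\xi_i\ne0$. After rescaling $v$ and $t$ by $\xi_i$, it suffices to treat $y=\varphi(v)x$ in place of $\psi(v)x$, for a fixed $\varphi$ supported in $\{|\xi-1|\le1/|K|\}$. Put
$$S(R)=\sup_u\mathbb E_{|t|\le R}\|\chi(u+tv)y\|,$$
the supremum being over all affine $u$. Then $S(R)\le C\|y\|$ for all $R$.

Let $|\tau|\le|K|$. At any point of $W^*$ where $|u+(t+\tau)v|\le2$ and $|v-1|\le1/|K|$, we have $|u+tv+\tau|\le3$ and $|u+tv|\le4|K|$. Hence
$$\chi(u+(t+\tau)v)\,y=\chi(u+(t+\tau)v)\;\chi\big(c(u+tv)+c\tau\big)\;\chi\big(c(u+tv)/K\big)\,y.$$
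The first factor on the right is uniformly bounded, and the third does not depend on $\tau$. Applying (3.3) to the second factor gives
$$\mathbb E_{|\tau|\le|K|}\|\chi(u+(t+\tau)v)y\|\le C|K|^{-1/q}\,\big\|\chi\big(c(u+tv)/K\big)y\big\|.$$
Now average over $|t|\le2R$, use (3.1), and substitute $t'=ct/K$. We obtain
$$S(R)\le C'|K|^{-1/q}\,S\big(2|c|R/|K|\big)\qquad(R\ge|K|),$$
with $C'$ independent of $K$. Choose $K$ so that $C'|K|^{-1/q}\le1/2$. Since $2|c|/|K|<1$, iteration gives $S(R)\le CR^{-\eta}\|y\|$. ∎

**Proposition 3.2.** *Let $Q(t)=\sum_{j=0}^dt^jw_j$, with $w_j\in W$ and $d\in\{1,2\}$. For $\lambda\in k$ with $|\lambda|\ge1$,*
$$\mathbb E_{|t|\le1}\|\chi(Q(t))x\|\le C\|\chi(w_d/\lambda)x\|+C|\lambda|^{-\eta/d^2}\|x\|.$$

*Proof.* By (3.2) and summation of a geometric series, it suffices to prove, for all $|\lambda|\ge1$, that
$$\mathbb E_{|t|\le1}\|\chi(Q(t))y\|\le C|\lambda|^{-\eta/d^2}\|x\|,\qquad\text{where }y=\psi(w_d/\lambda)x.\tag{3.4}$$
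For $d=1$, this is Lemma 3.1 with $v=w_1/\lambda$ and $R=|\lambda|$.

Let $d=2$. Choose $\sigma\in k$ with $2|\varpi\lambda|\le|\sigma|^4\le C|\lambda|$. We have
$$Q(t+\tau/\sigma^2)=Q(t)+\tau Q'(t)/\sigma^2+\tau^2w_2/\sigma^4.$$
For $|\tau|\le1$, the last term has absolute value at most $1$ on the support of $\psi(w_2/\lambda)$. Therefore
$$\chi\big(Q(t+\tau/\sigma^2)\big)y=\chi\big(Q(t+\tau/\sigma^2)\big)\,\chi\big(cQ(t)+\tau cQ'(t)/\sigma^2\big)y.$$
The case $d=1$ of the proposition, in the variable $\tau$ and with parameter $\sigma$, gives
$$\mathbb E_{|\tau|\le1}\big\|\chi\big(Q(t+\tau/\sigma^2)\big)y\big\|\le C\big\|\chi\big(cQ'(t)/\sigma^3\big)y\big\|+C|\sigma|^{-\eta}\|x\|.\tag{3.5}$$
Next,
$$cQ'(t)/\sigma^3=cw_1/\sigma^3+t\,(2c\lambda/\sigma^3)\,(w_2/\lambda),\qquad|2c\lambda/\sigma^3|\ge|\sigma|/C.$$
By Lemma 3.1, the average over $|t|\le2$ of the first term on the right of (3.5) is at most $C|\sigma|^{-\eta}\|x\|$. Since $|\sigma|\ge|\lambda|^{1/4}$, (3.1) now yields (3.4). ∎

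We also need two elementary bounds. Put $\mathsf A(w)=\mathbb E_{|t|\le1}\rho(tw)$. For $w\in W$ and $\lambda\in k^\times$,
$$\|\mathsf A(\lambda w)(1-\chi(w))\|\le C/|\lambda|,\qquad\|\chi(\lambda w)(\rho(w)-1)\|\le C/|\lambda|.\tag{3.6}$$
For the first, integrate $\|\mathsf A(\lambda w)(1-\rho(yw))\|\le2|y|/|\lambda|$ against $|\check\chi(y)|$, and use $\int\check\chi=1$. The second follows from $\|\check\chi(\cdot-1/\lambda)-\check\chi\|_1\le C/|\lambda|$.

## 4. Proof of Theorem C

### 4.1. A nilpotent subgroup

Call $\alpha,\gamma\in\Psi$ *linked* if their angle is $60^\circ$ in Case I, or $90^\circ$ in Case II. Put $d=1$ in Case I and $d=2$ in Case II. For linked roots, $\beta=(\gamma-\alpha)/d$ is a root, $2\beta$ is not a root, and
$$\alpha(\beta^\vee)=-d,\qquad\gamma(\beta^\vee)=d.$$

Fix linked roots $\alpha,\gamma$ and $0\ne Z\in\mathfrak g_\gamma$. Take $Y\in\mathfrak g_\beta$ from an $\mathfrak{sl}_2$-triple as in §2. By $\mathfrak{sl}_2$-theory, $(\operatorname{ad}Y)^d:\mathfrak g_\alpha\to\mathfrak g_\gamma$ is bijective. Also $\gamma+\beta$ is not a root. So there is $V_0\in\mathfrak g_\alpha$ with
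$$v(t):=\mathrm{Ad}(\exp(-tY))V_0=\sum_{j=0}^dt^jV_j,\qquad V_j\in\mathfrak g_{\alpha+j\beta},\quad V_d=Z.$$
The sum of two distinct roots among the $\alpha+j\beta$ is too long to be a root. Hence $W=\operatorname{span}(V_0,\dots,V_d)$ is abelian. The group $N=\exp(kY+W)$ is nilpotent, and $z=\exp Z$ is central in it.

For an integer $m\ge0$, put $\lambda=\varpi^m$ and define measures on $N$ by
$$A_m=\mathbb E_{|t|\le1}\exp(t\lambda^5V_0),\qquad B_m=\mathbb E_{|t|\le1}\exp(tY/\lambda),\qquad\mu_m=A_m(z-1)B_m.$$

**Lemma 4.1.** *Every isometric representation $\rho$ of $N$ on a space in $\mathcal E$ satisfies $\|\rho(\mu_m)\|\le C|\lambda|^{-\eta/4}$.*

*Proof.* We apply §3 to the restriction of $\rho$ to $\exp W\cong W$. Put $x'=(\rho(z)-1)x$. Since $\exp(yV_0)\exp(tY)=\exp(tY)\exp(yv(t))$,
$$\rho(\mu_m)x=\mathbb E_{|t|\le1}\,\rho(\exp(tY/\lambda))\,\mathsf A\big(\lambda^5v(t/\lambda)\big)x'.$$
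The first bound in (3.6) gives
$$\|\rho(\mu_m)x\|\le\mathbb E_{|t|\le1}\big\|\chi\big(\lambda^4v(t/\lambda)\big)x'\big\|+C|\lambda|^{-1}\|x\|.$$
The polynomial $\lambda^4v(t/\lambda)$ has leading coefficient $\lambda^{4-d}Z$. By Proposition 3.2, the average is at most
$$C\|\chi(\lambda^{3-d}Z)x'\|+C|\lambda|^{-\eta/4}\|x\|.$$
The second bound in (3.6) gives $\|\chi(\lambda^{3-d}Z)x'\|\le C|\lambda|^{-1}\|x\|$. ∎

**Lemma 4.2.** *There are $c_1,C_1>0$, depending only on $G,\ell,\mathcal E$, with the following property. If $\alpha,\gamma$ are linked, $z\in\exp\mathfrak g_\gamma$, $f_1,f_2\in\mathcal D$ and $0<s\le1$, then*
$$\|f_1a_H(z-1)f_2\|_s\le C(z,f_1,f_2)\,e^{-c_1\alpha(H)+C_1s|H|}\qquad(H\in\Lambda).$$

*Proof.* We may assume $z\ne1$ and use the notation above. We first transfer Lemma 4.1 to two-step representations.

Choose $b=a_{H_1}$ with $\alpha(H_1),\beta(H_1)\le-1$, depending only on $\alpha$ and $\gamma$. Let $U$ be a compact symmetric neighbourhood of $1$ in $N$ containing all products $\exp(t_1V_0)\exp(t_2Z)\exp(t_3Y)$ with $|t_i|\le1$. Put $U_m=b^{5m}Ub^{-5m}$. Then $U_m$ contains the support of $\mu_m$. The ratio of Haar measures $|U_m^2|/|U_m|$ does not depend on $m$, and $\ell\le10m\ell(b)+C$ on $U_m^2$.

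Take a two-step representation as in the definition of $\|\cdot\|_s$, and $x\in X_0$. Let $\rho$ be the left regular representation of $N$ on $L^2(N;X_1)\in\mathcal E$. Put $\xi(h)=1_{U_m^2}(h)\pi_0(h^{-1})x$. For $h\in U_m$,
$$\pi(\mu_m)x=\pi_1(h)\big[(\rho(\mu_m)\xi)(h)\big].$$
Taking the $L^2$-average over $U_m$ and using Lemma 4.1 gives
$$\|\mu_m\|_s\le C|\lambda|^{-\eta/4}e^{20sm\ell(b)}.\tag{4.1}$$

If $\alpha(H)<0$, the lemma follows from (2.1). Otherwise take $m=\lfloor\alpha(H)/6\rfloor$. Then $a_HA_ma_H^{-1}$ is supported on $\{\exp tV_0:|t|\le|\lambda|^{-1}\}$. By smoothness, the functions
$$f_1(a_HA_ma_H^{-1})-f_1\qquad\text{and}\qquad B_mf_2-f_2$$
have $L^1$-norm $O(|\lambda|^{-1})$, and their supports lie in a fixed compact set. By (2.1),
$$\|f_1a_H(z-1)f_2-f_1a_H\mu_mf_2\|_s\le C|\lambda|^{-1}e^{s\ell(a_H)}.$$
Also $\|f_1a_H\mu_mf_2\|_s\le Ce^{s\ell(a_H)}\|\mu_m\|_s$. Now apply (4.1), noting that $m$ and $\ell(a_H)$ are $O(|H|)$. ∎

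### 4.2. Convergence in a chamber

Fix $f_1,f_2\in\mathcal D$ and put $F(H)=f_1a_Hf_2$. Let $\Pi$ be a base of $\Psi$, with closed chamber $\mathcal C\subset\mathfrak a$. Then $\Pi^\vee$ is a basis of $\Lambda$.

Let $\delta\ne\delta'$ belong to $\Pi$. Each of $\delta$ and $-\delta$ is linked to a root $\alpha$ such that $\alpha\ge\delta'$ on $\mathcal C$. In Case II, take $\alpha=\delta'$. In Case I, let $\sigma$ be the sum of the simple roots on the path from $\delta$ to $\delta'$ in the Dynkin diagram, omitting $\delta$. Then $\sigma$ is a root with $\sigma(\delta^\vee)=-1$. So $\sigma$ is linked to $-\delta$, and $\sigma+\delta$ is linked to $\delta$.

Write $a_{\pm\delta^\vee}$ as a product of elements of $\exp\mathfrak g_\delta$ and $\exp\mathfrak g_{-\delta}$. Apply Lemma 4.2 to each factor, using the identity
$$(gh-1)f_2=(g-1)(hf_2)+(h-1)f_2.$$
For $H\in\Lambda$ within any fixed distance of $\mathcal C$, we get
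$$\|F(H\pm\delta^\vee)-F(H)\|_s\le Ce^{-c_1\delta'(H)+C_1s|H|}\qquad(\delta'\ne\delta).\tag{4.2}$$

Extend $F$ to $\mathfrak a$ by rounding down coordinates in the basis $\Pi^\vee$. For $\varepsilon>0$ and real $m\ge1$, call a segment $[H,H']\subset\mathcal C$ *$(\varepsilon,m)$-good* if:

* $|H|,|H'|\le m/\varepsilon$;
* whenever the $\delta^\vee$-coordinate of $H'-H$ is nonzero, some $\delta'\in\Pi\setminus\{\delta\}$ is at least $\varepsilon m$ at both endpoints.

A good segment is followed, within bounded distance, by a lattice path of $O(m)$ steps that changes only those coordinates. So (4.2) gives
$$\|F(H)-F(H')\|_s\le Cm\,e^{(-c_1\varepsilon+C_1s/\varepsilon)m}.\tag{4.3}$$

Let $H\in\mathcal C$, and suppose that $m=\max_{\delta\in\Pi}\delta(H)=\delta_1(H)$ is at least $1$. Note that $m$ is comparable to $|H|$. Define $H_0$ by $\delta(H_0)=1$ for all $\delta\in\Pi$. Let $R$ be the element of $\operatorname{span}\{\delta^\vee:\delta\ne\delta_1\}$ with $\delta(R)=1$ for all $\delta\ne\delta_1$. For a small $\varepsilon_0>0$ depending only on $\Psi$, the point $H'=H+\varepsilon_0mR$ satisfies
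$$\delta_1(H')\ge m/2,\qquad\delta(H')\ge\varepsilon_0m\quad(\delta\ne\delta_1).$$
Since $r\ge2$, the segments
$$[H,H'],\qquad[H',mH_0],\qquad[mH_0,m'H_0]\quad(m\le m'\le m+1)$$
are all $(\varepsilon,m)$-good, for an $\varepsilon$ depending only on $\Psi$.

Fix $s\le1$ with $0<s<c_1\varepsilon^2/(2C_1)$. By (4.3) for the third segment, $F(mH_0)$ converges exponentially fast in $\mathcal B_s$ to a limit $P_{\mathcal C}$. The first two segments then give
$$\|F(H)-P_{\mathcal C}\|_s\le Ce^{-\kappa|H|}\qquad(H\in\Lambda\cap\mathcal C),$$
with $s$ and $\kappa$ independent of $f_1,f_2$.

Adjacent chambers share infinitely many points of $\Lambda$, again because $r\ge2$. So the limit does not depend on $\mathcal C$. Denote it by $P(f_1,f_2)$.

### 4.3. Invariance of the limit

For each $\alpha\in\Phi$, fix $H_\alpha\in\Lambda$ with $\alpha(H_\alpha)\ge1$. Decrease $s$ so that $e^{s\ell(a_{H_\alpha})}<2$ for every $\alpha$.

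Let $g\in\exp\mathfrak g_\alpha$ and $a=a_{H_\alpha}$. Then $a^nga^{-n}\to1$ at rate $O(2^{-n})$. By smoothness and (2.1),
$$\|f_1a^n(g-1)f_2\|_s+\|f_1(g-1)a^{-n}f_2\|_s\le C\,2^{-n}e^{sn\ell(a)}\longrightarrow0.$$
These elements $g$ generate $G$. Hence
$$P(f_1,gf_2)=P(f_1,f_2)=P(f_1g,f_2)\qquad(g\in G).$$

By the Banach–Steinhaus theorem, $P(\cdot,\cdot)$ is continuous on $\mathcal D$ in each variable. A left or right invariant distribution on the unimodular group $G$ is a multiple of Haar measure. It follows that $P(f_1,f_2)=(\int f_1)(\int f_2)P$ for a single $P\in\mathcal B_s$. Finally, $gP(f_1,f_2)h=P(gf_1,f_2h)$, so $gPh=P$. This proves Theorem C. ∎

## 5. Proof of Theorem A

Let $G$ be a connected simple Lie group of rank at least 2. Fix a probability density $f\in\mathcal D$ and $0\ne H\in\Lambda$. For small $\varepsilon>0$ and large $n$, the measure $m_n=fa_{\lfloor\varepsilon n\rfloor H}f$ is supported in $\{\ell\le n\}$. For the remaining $n$, let $m_n$ be the Dirac mass at $1$. Theorem C, applied to $(\pi_0/L,\pi_1/L)$, shows that these measures satisfy $(*_{\mathcal E})$.

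We now use three results of [dlS].

* Higher rank simple groups over non-Archimedean fields have $(*_{\mathcal E})$ (Theorem 1.4).
* Property $(*_{\mathcal E})$ passes to finite products (§2).
* For a class stable under $X\mapsto L^2(\Omega;X)$, it passes from a higher rank group to its lattices (§5).

Together they prove the first assertion.

Let $g\cdot x=\pi(g)x+b(g)$ be a uniformly Lipschitz affine action on a space $X$ of nontrivial type. The space $X\oplus\mathbb C$ has nontrivial type, and the representation
$$\tilde\pi(g)(x,t)=(\pi(g)x+tb(g),\,t)$$
has norm $O(1+\ell(g))$. So $\tilde\pi(m_n)(0,1)$ converges to an invariant vector, necessarily of the form $(x,1)$. Then $x$ is a fixed point. ∎

## 6. Decay implies vanishing below the rank

From now on $G$ has finite centre. The next result needs no assumption on the geometry of $X$.

**Theorem 6.1.** *Let $\pi$ be a continuous representation of $G$ on a Banach space $X$. Suppose that, for all $f_1,f_2\in\mathcal D$ and $x\in X$, the norm $\|\pi(f_1a_Hf_2)x\|$ decays faster than every power of $|H|$ on $\Lambda$. Then $H^j_c(G,X)=0$ for all $j<r$.*

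This implies Theorem B(1). Indeed, $\pi(P)$ is an equivariant projection onto $X^G$, and by Theorem C its kernel satisfies the hypothesis.

We use homogeneous cochains. The symbol $H^j$ without a subscript denotes the cohomology of an *abstract* group, with no continuity required. Define
$$M=\operatorname{span}\{\pi(f)x:f\in\mathcal D,\ x\in X\},$$
$$M'=\{u:\mathcal D\to X\text{ continuous and linear}:\ u(gf)=\pi(g)u(f)\text{ for all }g,f\}.$$
The group $G$ acts on $M$ by $\pi$, and on $M'$ by $(g\cdot u)(f)=u(fg)$. The map
$$\iota:X\to M',\qquad\iota(x)(f)=\pi(f)x,$$
is equivariant.

**Lemma 6.2.** *The map $\iota_*:H^j(G,M)\to H^j(G,M')$ is zero for $j<r$.*

*Proof.* **The opposition complex.** Let $\mathcal O$ be the complex of ordered pairs of opposite simplices in the spherical Tits building of $G$. It has dimension $r-1$. By von Heydebreck's theorem [vH] it is spherical, so its reduced homology vanishes in degrees below $r-1$.

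For $\emptyset\ne J\subset\{1,\dots,r\}$, the group $G$ is transitive on the simplices of type $J$. The stabiliser $L_J$ of the standard one is the intersection of two opposite parabolic subgroups. It is the Levi subgroup centralising the fundamental coweights of $\Phi$ indexed by $J$. Thus the augmented chain complex of $\mathcal O$ is
$$C_{-1}=\mathbb Z,\qquad C_n=\bigoplus_{|J|=n+1}\mathbb Z[G/L_J]\quad(0\le n\le r-1),$$
and it is exact except at $C_{r-1}$.

Choose a positive multiple $H_i\in\Lambda$ of the $i$-th fundamental coweight, and put $a_i=a_{H_i}$. Then $a_i$ is a central element of $L_J$ whenever $i\in J$.

**Localisation.** Make $M$ a $\mathbb C[T_1,\dots,T_r]$-module by letting $T_i$ act as $\pi(a_i)$. Let $M_J$ be the localisation of $M$ in which the elements $1-T_i$, $i\in J$, are inverted. It is an $L_J$-module. For $J\subset J'$, the natural map $M_J\to M_{J'}$ is $L_{J'}$-equivariant.

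Take $i\in J$. A central element acts trivially on group cohomology, so $1-a_i$ induces zero on $H^*(L_J,M_J)$. But $1-a_i$ is an automorphism of the module $M_J$. Therefore
$$H^*(L_J,M_J)=0\qquad(J\ne\emptyset).\tag{6.1}$$

An element of $M_J$ is a fraction $x/Q$, with $x\in M$ and $Q=\prod_{i\in J}(1-T_i)^{n_i}$. Expand $1/Q=\sum_{m\in\mathbb N^J}c_mT^m$ as a formal power series, and define
$$\iota_J(x/Q)(f)=\sum_mc_m\,\pi(f)\,\pi\Big(\prod_{i\in J}a_i^{m_i}\Big)x.$$
The coefficients $c_m$ grow polynomially, and the $H_i$ are linearly independent. So the decay hypothesis makes the series converge absolutely. By Banach–Steinhaus the sum is continuous in $f$, and it defines an element of $M'$.

By absolute convergence, the sum is unchanged when $x$ and $Q$ are both multiplied by $1-T_i$. Hence $\iota_J:M_J\to M'$ is well defined. It is $L_J$-equivariant, because $L_J$ commutes with the $a_i$, $i\in J$. The maps $\iota_J$ are compatible with $\iota$ and with the maps $M_J\to M_{J'}$.

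**Two double complexes.** Put
$$D^{n,j}=\bigoplus_{|J|=n+1}\operatorname{Map}_{L_J}(G^{j+1},M_J),\qquad E^{n,j}=\bigoplus_{|J|=n+1}\operatorname{Map}_{L_J}(G^{j+1},M'),$$
where $\operatorname{Map}_L$ denotes all $L$-equivariant maps. The differential in $j$ is the homogeneous coboundary. The differential in $n$ is the alternating sum of the maps attached to inclusions $J\subset J'$. The maps $\iota_J$ give a commutative square
$$\begin{array}{ccc}H^j(G,M)&\longrightarrow&H^j(\operatorname{Tot}D)\\ \downarrow&&\downarrow\\ H^j(G,M')&\longrightarrow&H^j(\operatorname{Tot}E).\end{array}$$
The columns of $D$ compute the groups in (6.1). So $H^*(\operatorname{Tot}D)=0$, and it remains to show that the bottom arrow is injective for $j<r$.

Augment $E$ by $E^{-1,j}=\operatorname{Map}_G(G^{j+1},M')$. For all $n\ge-1$, compatibly with the differentials in $n$,
$$E^{n,j}=\operatorname{Hom}_G(C_n\otimes\mathbb Z[G^{j+1}],M')\cong\operatorname{Hom}_{\mathbb Z}(C_n\otimes\mathbb Z[G^j],M').$$
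The complex $C_\bullet$ consists of free abelian groups and is exact below degree $r-1$. So the augmented rows are exact for $n<r-1$. The augmented total complex therefore has no cohomology in degrees below $r-1$. By the long exact sequence, its cohomology in degree $j-1$ surjects onto the kernel of the bottom arrow. That kernel is thus zero for $j<r$. ∎

To return to continuous cohomology, we use a transfer through a cocompact lattice.

**Lemma 6.3.** *There is a cochain map $\mathcal T$ from abstract $M'$-valued cochains of $G$ to continuous $X$-valued cochains with the following property. For every continuous $X$-valued cocycle $c$, the cocycle $\mathcal T\iota c$ takes values in $M$ and represents the same class as $c$ in $H_c^*(G,X)$.*

*Proof.* The group $G$ has a cocompact lattice $\Delta$ [Bo, BH]. Normalise Haar measure so that $G/\Delta$ has volume $1$. Choose $0\le\theta\in\mathcal D$ with $\sum_{\gamma\in\Delta}\theta(h\gamma)=1$ for all $h\in G$. For $\mathbf g\in G^{j+1}$ and $\boldsymbol\gamma\in\Delta^{j+1}$, define $\Theta_{\mathbf g,\boldsymbol\gamma}\in\mathcal D$ by
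$$\Theta_{\mathbf g,\boldsymbol\gamma}(h)=\prod_{i=0}^j\theta(g_i^{-1}h\gamma_i).$$
For an equivariant map $u:G^{j+1}\to M'$, set
$$(\mathcal Tu)(\mathbf g)=\sum_{\boldsymbol\gamma\in\Delta\backslash\Delta^{j+1}}u(\boldsymbol\gamma)\big(\Theta_{\mathbf g,\boldsymbol\gamma}\big).$$

By the definition of the action on $M'$, each term depends only on the orbit of $\boldsymbol\gamma$. For $\mathbf g$ in a compact set, only finitely many orbits contribute. The map $\mathbf g\mapsto\Theta_{\mathbf g,\boldsymbol\gamma}$ is continuous into $\mathcal D$, so $\mathcal Tu$ is continuous. It is equivariant because $\Theta_{g\mathbf g,\boldsymbol\gamma}=g\,\Theta_{\mathbf g,\boldsymbol\gamma}$. Summing over an omitted variable and using $\sum_\gamma\theta(h\gamma)=1$ gives $\mathcal Td=d\mathcal T$.

The value $(\mathcal T\iota c)(\mathbf g)$ is a finite sum of vectors $\pi(\Theta_{\mathbf g,\boldsymbol\gamma})c(\boldsymbol\gamma)$, so it lies in $M$.

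For $g\in G$ and $h\Delta\in G/\Delta$, let $\nu_g^h$ be the finitely supported probability measure giving mass $\theta(g^{-1}h\gamma)$ to $h\gamma$. Extend $c$ multilinearly to such measures. Unfolding the sum gives
$$(\mathcal T\iota c)(\mathbf g)=\int_{G/\Delta}c(\nu^h_{g_0},\dots,\nu^h_{g_j})\,dh.$$
The prism identity now gives $\mathcal T\iota c-c=db$, where
$$b(g_0,\dots,g_{j-1})=\sum_{i=0}^{j-1}(-1)^i\int_{G/\Delta}c(g_0,\dots,g_i,\nu^h_{g_i},\dots,\nu^h_{g_{j-1}})\,dh.$$
This cochain is continuous. It is equivariant because $\nu^{g'h}_{g'g}=g'\nu_g^h$. ∎

*Proof of Theorem 6.1.* The decay hypothesis excludes nonzero invariant vectors, which settles $j=0$. Let $c$ be a continuous cocycle of degree $1\le j<r$. By Lemma 6.3, it is cohomologous to the $M$-valued cocycle $c'=\mathcal T\iota c$. By Lemma 6.2, $\iota c'=du$ for some abstract $M'$-valued cochain $u$. By Lemma 6.3 again, $c'$ is cohomologous to $\mathcal T\iota c'=d(\mathcal Tu)$. Since $\mathcal Tu$ is continuous, the class of $c$ is zero. ∎

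## 7. Lattices: proof of Theorem B(2)

Theorem A gives an invariant decomposition $X=X^\Gamma\oplus X'$, so we may assume $X^\Gamma=0$. Let $1\le j<r$. We follow the induction method of [BS1], giving the details for Banach coefficients.

Choose a Borel fundamental domain $\Omega$, with $G=\bigsqcup_\gamma\Omega\gamma$, that contains a neighbourhood of $1$. If $\Gamma$ is uniform, take $\Omega$ relatively compact. Otherwise $G$ is a real group, and we use three known facts.

1. The domain $\Omega$ can be chosen so that $\int_\Omega\ell^n<\infty$ for all $n$ [dlS, §5].
2. The word length of $\Gamma$ is comparable to $\ell|_\Gamma$ [LMR].
3. The group $\Gamma$ has a classifying space with finite skeleta. In its universal cover, for $2\le n<r$, every cellular $(n-1)$-cycle bounds an $n$-chain whose $\ell^1$-norm is polynomially bounded in that of the cycle [LY].

**Polynomial representatives.** Suppose $\Gamma$ is non-uniform. Construct an equivariant chain map, in degrees below $r$, from the homogeneous bar resolution to the cellular chain complex in fact 3. Use shortest paths in degree 1, and the fillings of fact 3 in higher degrees. By induction and fact 2, the image of a simplex has $\ell^1$-norm polynomially bounded in the diameter of the simplex.

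An equivariant cellular cocycle is bounded on cells, since there are finitely many orbits of cells in each degree and the action on $X$ is isometric. Hence every class in $H^j(\Gamma,X)$ has a representative $c$ satisfying, for some $C$ and $n$,
$$\|c(\gamma_0,\dots,\gamma_j)\|\le C\Big(1+\max_i\ell(\gamma_0^{-1}\gamma_i)\Big)^n.\tag{7.1}$$
If $\Gamma$ is uniform, let $c$ be any representative.

**Induction.** Let $I\cong L^2(\Omega;X)$ be the space of measurable maps $\xi:G\to X$ with $\xi(h\gamma)=\pi(\gamma)^{-1}\xi(h)$ and $\int_\Omega\|\xi\|^2<\infty$. It has nontrivial type. Left translation is a continuous isometric representation of $G$ on $I$, and $I^G\cong X^\Gamma=0$. By Theorem B(1), $H^j_c(G,I)=0$.

Define $w:G\to\Gamma$ by $g\in w(g)\Omega^{-1}$. Then $w(\gamma g)=\gamma w(g)$, and $w=1$ near the identity. Define $D$ on $G/\Gamma$ by $D(\omega\Gamma)=\ell(\omega)$ for $\omega\in\Omega$. Then
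$$\ell\big(w(h^{-1}g_0)^{-1}w(h^{-1}g_i)\big)\le D(g_0^{-1}h\Gamma)+\ell(g_0^{-1}g_i)+D(g_i^{-1}h\Gamma).$$
Consequently
$$\hat c(\mathbf g)(h)=c\big(w(h^{-1}g_0),\dots,w(h^{-1}g_j)\big)$$
defines a measurable, locally bounded, equivariant $I$-valued cocycle. In the non-uniform case, local boundedness follows from (7.1) and fact 1. In the uniform case, it follows because $D$ is bounded.

Let $\varphi\in\mathcal D$ be a probability density supported so close to $1$ that $w=1$ on $(\operatorname{supp}\varphi)^2$. The cocycle
$$\mathbf g\longmapsto\int\hat c(g_0y_0,\dots,g_jy_j)\prod_i\varphi(y_i)\,dy$$
is continuous. It therefore equals $dB$ for a continuous equivariant $I$-valued cochain $B$. Put
$$B^\flat(g_0,\dots,g_{j-1})=B(1,g_0^{-1}g_1,\dots,g_0^{-1}g_{j-1})(g_0^{-1}).$$
By Fubini's theorem, this is an almost everywhere defined, locally integrable, $\Gamma$-equivariant $X$-valued function. It satisfies $B(\mathbf g)(h)=B^\flat(h^{-1}\mathbf g)$ almost everywhere. Hence, almost everywhere,
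$$dB^\flat(\mathbf g)=\int c\big(w(g_0y_0),\dots,w(g_jy_j)\big)\prod_i\varphi(y_i)\,dy.$$
Define the equivariant cochain
$$b(\gamma_0,\dots,\gamma_{j-1})=\int B^\flat(\gamma_0y_0,\dots,\gamma_{j-1}y_{j-1})\prod_i\varphi(y_i)\,dy.$$
Since $w(\gamma yy')=\gamma$ for $y,y'\in\operatorname{supp}\varphi$, we get $db=c$. Thus $H^j(\Gamma,X)=0$.

**Degree $r$.** We use an ultrapower argument, as in [BS2]. Compute cohomology from a resolution by finitely generated free $\mathbb Q\Gamma$-modules, so that the cochain spaces are finite powers of $X$. By Theorem A, $\|\pi(m_n)\|<1$ for large $n$. So an ultrapower $X_{\mathcal U}$ has no nonzero invariant vectors. It also has nontrivial type, and therefore $H^{r-1}(\Gamma,X_{\mathcal U})=0$.

Suppose the coboundary from degree $r-1$ to degree $r$ does not have closed range. Then there are unit cochains $x_n$ of degree $r-1$ with $dx_n\to0$ and $\operatorname{dist}(x_n,\ker d)\ge1/2$. They define a cocycle with values in $X_{\mathcal U}$ that is not a coboundary, a contradiction. Hence $H^r(\Gamma,X)$ is Hausdorff. ∎

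## References

* [BBBS] S. Bader, S. Bader, U. Bader, R. Sauer, *Fixed point properties and cohomology of Banach representations of arithmetic groups*, arXiv:2609.24951.
* [BFGM] U. Bader, A. Furman, T. Gelander, N. Monod, *Property (T) and rigidity for actions on Banach spaces*, Acta Math. 198 (2007).
* [BS1] U. Bader, R. Sauer, *Higher Kazhdan property and unitary cohomology of arithmetic groups*, arXiv:2308.06517.
* [BS2] U. Bader, R. Sauer, *Higher property T and below-rank phenomena of lattices*, arXiv:2511.20192.
* [Bo] A. Borel, *Compact Clifford–Klein forms of symmetric spaces*, Topology 2 (1963).
* [BH] A. Borel, G. Harder, *Existence of discrete cocompact subgroups of reductive groups over local fields*, J. Reine Angew. Math. 298 (1978).
* [BT] A. Borel, J. Tits, *Groupes réductifs*, Publ. Math. IHÉS 27 (1965).
* [BR] M. Bourdon, B. Rémy, *Non-vanishing for group $L^p$-cohomology of solvable and semisimple Lie groups*, J. Éc. polytech. Math. 10 (2023).
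* [B1] J. Bourgain, *A Hausdorff–Young inequality for B-convex Banach spaces*, Pacific J. Math. 101 (1982).
* [B2] J. Bourgain, *Vector-valued Hausdorff–Young inequalities and applications*, in Lecture Notes in Math. 1317, Springer, 1988.
* [vH] A. von Heydebreck, *Homotopy properties of certain complexes associated to spherical buildings*, Israel J. Math. 133 (2003).
* [dLdlS1] T. de Laat, M. de la Salle, *Strong property (T) for higher rank simple Lie groups*, Proc. London Math. Soc. 111 (2015).
* [dLdlS2] T. de Laat, M. de la Salle, *Actions of higher rank groups on uniformly convex Banach spaces*, arXiv:2303.01405.
* [L1] V. Lafforgue, *Un renforcement de la propriété (T)*, Duke Math. J. 143 (2008).
* [L2] V. Lafforgue, *Propriété (T) renforcée banachique et transformation de Fourier rapide*, J. Topol. Anal. 1 (2009).
* [LY] E. Leuzinger, R. Young, *Filling functions of arithmetic groups*, Ann. of Math. 193 (2021).
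* [Li] B. Liao, *Strong Banach property (T) for simple algebraic groups of higher rank*, J. Topol. Anal. 6 (2014).
* [LMR] A. Lubotzky, S. Mozes, M. S. Raghunathan, *The word and Riemannian metrics on lattices of semisimple groups*, Publ. Math. IHÉS 91 (2000).
* [M] G. A. Margulis, *Discrete subgroups of semisimple Lie groups*, Springer, 1991.
* [O] I. Oppenheim, *Banach property (T) for $\mathrm{SL}_n(\mathbb Z)$ and its applications*, Invent. Math. 234 (2023).
* [dlS] M. de la Salle, *Strong property (T) for higher-rank lattices*, Acta Math. 223 (2019).
* [Y] J. Yao, *Strong Banach property (T) for $\mathrm{SL}_3(\mathbb R)$*, arXiv:2611.30842.
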